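\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\bfI}{\mathbf I}
\newcommand{\bfJ}{\mathbf J}
\newcommand{\one}{\mathbf 1}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfE}{\mathsf E}
\newcommand{\sfF}{\mathsf F}
\newcommand{\sfPhi}{\mathsf\Phi}
\newcommand{\eps}{\varepsilon}
\newcommand{\fml}{[\![\hbar]\!]}
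\newcommand{\Uhg}{U_\hbar\g}
\newcommand{\wt}{\widetilde}
\newcommand{\wo}{\wt\omega}
\newcommand{\dlog}{d\log}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Shift operators and the Casimir connection]
{Shift operators and the monodromy of the Casimir connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Toledano Laredo's theorem that the Casimir connection
of a complex semisimple Lie algebra $\g$ has the quantum Weyl group action of
$\Uhg$ as its monodromy. The generators of $\Uhg$ are written down directly in
$U\g\fml$, one pair for each wall of the Weyl chamber, and their relations are
deduced from a shift operator built from a Fuchsian system. The only
transcendental identity needed, besides the reflection formula for $\Gamma$, is
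the connection formula for Gauss' hypergeometric function. The quasi--Coxeter
quasitriangular quasibialgebra structure on $U\g\fml$, on which the original
proof rests, is recovered as a consequence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The Drinfeld--Kohno theorem has a counterpart for the braid group of any
complex semisimple Lie algebra $\g$, in which the Casimir connection replaces
the Knizhnik--Zamolodchikov (KZ) equations and Lusztig's symmetries replace the
$R$--matrix. It was conjectured by De Concini (unpublished) and Toledano
Laredo, and proved by the latter, first for $\mathfrak{sl}_n$ \cite{TL1} and
then in general \cite{TL2,TL3}. Appel and Toledano Laredo extended it to
symmetrisable Kac--Moody algebras \cite{ATL}. This paper contains a direct and
elementary proof for all semisimple $\g$.

\subsection{}\label{ss:Casimir}

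Choose a Cartan subalgebra $\h\subset\g$, with roots $\sfPhi$, positive roots
$\sfPhi_+$, simple roots $\{\alpha_i\}_{i\in\bfI}$, coroots $h_\alpha$ and Weyl
group $W$. Let $e_i,f_i,h_i$ be Chevalley generators, and $\slt^i$ their span.
Choose also a non--degenerate invariant symmetric form $(\cdot,\cdot)$, and root
vectors $x_\alpha$ with $(x_\alpha,x_{-\alpha})=1$. Set
\[
\K_\alpha=x_\alpha x_{-\alpha}+x_{-\alpha}x_\alpha,\qquad
C_\alpha=\K_\alpha+\tfrac14(\alpha,\alpha)h_\alpha^2,\qquad
\omega=\frac12\sum_{\alpha\in\sfPhi_+}\K_\alpha\,\dlog\alpha,
\]
and abbreviate $\K_{\alpha_i},C_{\alpha_i}$ to $\K_i,C_i$. The truncated
Casimir connection is $\nabla_\kappa=d-\sfh\omega$. The Casimir connection
$\nabla_C$ is obtained from it by replacing $\K_\alpha$ with $C_\alpha$. Both
are flat \cite{MTL,FMTV}. Throughout, $\hbar=\pi\iota\sfh$ is a formal
variable, where $\iota=\sqrt{-1}$.

Let $V$ be a finite--dimensional $\g$--module. The braid group $B_W$ acts by
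monodromy on the $V\fml$--valued horizontal sections over the fundamental
chamber \cite{MTL}. Its $i$th generator acts by
\[
\psi\longmapsto \wt s_i\cdot(\psi\circ s_i),\qquad
\wt s_i=\exp(e_i)\exp(-f_i)\exp(e_i),
\]
where $\psi$ is continued around the wall $\alpha_i=0$ so that $\arg\alpha_i$
increases by $\pi$.

\subsection{}\label{ss:main}

The group $B_W$ also acts on finite--dimensional modules over the quantum group
$\Uhg$, by Lusztig's operators $S^\hbar_{i,\kappa}$ or by their variants
$S^\hbar_{i,C}$ (see \ref{ss:conventions}). A quantum deformation of $V$ is a
$\Uhg$--module $\V$ which is topologically free over $\IC\fml$ and satisfies
$\V/\hbar\V\cong V$. We prove the following.

\begin{thm}[Toledano Laredo \cite{TL3}]
Let $\V$ be a quantum deformation of $V$. The monodromy representation of
$\nabla_C$ (resp.\ $\nabla_\kappa$) on $V\fml$ is isomorphic to the
representation of $B_W$ on $\V$ defined by the operators $S^\hbar_{i,C}$
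(resp.\ $S^\hbar_{i,\kappa}$).
\end{thm}

\subsection{}

The original proof has three parts. The quantum group is made into a
quasi--Coxeter quasitriangular quasibialgebra, and this structure is moved to
$U\g\fml$. Such structures are shown to be rigid by a cohomological argument.
Both steps are in \cite{TL2}. Finally, a structure which contains the Casimir
monodromy is built in \cite{TL3}, from an analysis of the dynamical KZ equations
in two and three points at their irregular singularities. The proof in
\cite{ATL} follows the same plan in a categorical setting.

Our proof of Theorem \ref{ss:main} uses none of these steps. It involves no KZ
associator, twist, rigidity theorem or irregular singularity.

\subsection{}

Instead, we write down an isomorphism $\Uhg\to U\g\fml$. Multiplying $e_i,f_i$
by suitable Gamma functions gives generators $\sfe_i,\sff_i$ of a copy of
$U_\hbar\slt$ in $U\slt^i\fml$. Up to a scalar normalisation of these
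generators, its quantum Weyl group operator is the local monodromy at the wall
$\alpha_i=0$. Parallel transport from that wall to a fixed base point turns
$\sfe_i,\sff_i$ into elements $\sfE_i,\sfF_i\in U\g\fml$. The $q$--Serre
relations follow formally from the other relations, so the whole problem is to
commute $\sfE_j$ past $\sfF_i$ when $i\neq j$.

\subsection{}

The tool for this is a \emph{shift operator}. Let $U$ be a fundamental
representation of $\g$, with highest weight vector $u$. For quantum groups, the
map $v\mapsto u\otimes v$ commutes, up to Cartan factors, with all Chevalley
generators but one. We construct a map $V\fml\to(U\otimes V)\fml$ which has this
property for the $\sfE_i,\sfF_i$. It is the holonomy from $0$ to $\infty$ of a
Fuchsian system in one extra variable.

It follows that the leading term in $\hbar$ of a commutator of $\sfE_j$ and
$\sfF_i$ is an element of $U\g$ which commutes with tensoring by many extremal
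vectors. By the PBW theorem, it must be a multiple of $e_jf_i$. This last
ambiguity is removed by a rescaling.

\subsection{}

The paper \cite{TL3} also proves a structural statement: the Casimir and KZ
monodromies fit into a quasi--Coxeter quasitriangular quasibialgebra, which is
isomorphic to $\Uhg$. We recover this as well (Theorem \ref{ss:structure}), by
combining our isomorphism with Drinfeld's theorem on the KZ equations. This
reverses the order of deduction of \cite{TL3}.

\subsection{}

Several of the ideas above have precedents. Appel and Gautam \cite{AG}
constructed an explicit isomorphism between quantum and classical
$\mathfrak{sl}_n$. They observed that for $n=2$ it matches the quantum Weyl
group operator with the Casimir monodromy, and suggested in \cite[\S1.7]{AG}
that this might lead to a direct proof for $\mathfrak{sl}_n$. Our rank one step
is a form of their observation. The Gamma factors we use are those which occur
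in Xu's realisation of $U_q\mathfrak{gl}_n$ by Stokes matrices \cite{Xu}. Boalch
\cite{Bo} proved the semiclassical version of Theorem \ref{ss:main} using Stokes
data, and Finkelberg and Schechtman \cite{FS} gave a microlocal reformulation
of the theorem.

Section \ref{se:holonomy} is a small piece of the theory of De Concini and
Procesi \cite{DCP}. The Fuchsian system of Section \ref{se:shift} was found by
applying the classical Laplace transform \cite{BJL} to the two--point
KZ--Casimir system of \cite{FMTV}. The shift operator may be regarded as a
Fuchsian substitute for the differential twist of \cite{TL3}, evaluated on a
highest weight vector. What we believe to be new is its use to obtain the
relations of $\Uhg$ in every type.

\subsection{Outline of the paper}

Section \ref{se:holonomy} proves a commutation rule for regularised holonomies.
Section \ref{se:rank one} contains the computations for $\slt$. The elements
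$\sfE_i,\sfF_i$ are defined in Section \ref{se:walls}, and the shift operator
in Section \ref{se:shift}. Theorem \ref{ss:main} is proved in Section
\ref{se:monodromy}. Section \ref{se:qc} derives the structural statement.

\section{Regularised holonomy}\label{se:holonomy}

In this section, we define parallel transport to a face of an orthant, and show
that compatible faces can be approached in either order.

Let $\A$ be a unital $\IC$--algebra. Functions with values in $\A\fml$, and
their limits, are understood coefficientwise in $\hbar$. Each coefficient takes
values in a finite--dimensional subspace of $\A$. A \emph{solution} of an
$\A$--valued one--form $\eta$ is a function $Y$ such that $dY=\sfh\eta Y$. We
call $\eta$ \emph{flat} if $d\eta=0=\eta\wedge\eta$.

\subsection{Normal form}\label{ss:normal}

The following is standard.

\begin{lemma}
Let $\eta=\eta_0+\eta_1$ be flat, where $\eta_0=\sum_kR_k\,\dlog z_k$ with
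$R_k\in\A$, and $\eta_1$ is holomorphic on a convex neighbourhood of
$0\in\IC^n$. Then the $R_k$ commute, and there is a unique holomorphic function
$G$ on that neighbourhood such that $G(0)=1$ and $G\prod_kz_k^{\sfh R_k}$ is a
solution of $\eta$. The restriction of $G$ to $z_k=0$ commutes with $R_k$.
\end{lemma}

\begin{proof}
The residue of $\eta\wedge\eta$ on $z_k=0$ vanishes. Thus $R_k$ commutes with
each $R_l$, and with the restriction of $\eta_1$ to $z_k=0$. The conditions on
$G=\sum_m\sfh^mG_m$ are $G_0=1$ and
\[dG_{m+1}=\eta G_m-G_m\eta_0,\qquad G_{m+1}(0)=0.\]
The right--hand side is closed, since $\eta$ and $\eta_0$ are flat. Suppose
that $G_m|_{z_k=0}$ commutes with $R_k$ for every $k$. Then the right--hand side
is holomorphic, and its restriction to $z_k=0$ commutes with $R_k$. Hence
$G_{m+1}$ exists, is unique, and has the same property.
\end{proof}

\subsection{Logarithmic forms}\label{ss:log}

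Let $\bfJ$ be a finite set. A \emph{logarithmic form} on $\IR_{>0}^\bfJ$ is a
finite sum $\eta=\sum_\ell A_\ell\,\dlog\ell$, where $A_\ell\in\A$ and the
$\ell$ are non--zero linear forms with non--negative coefficients. The support
of $\ell$ is the set of indices of its non--zero coefficients. Let $\one$ be the
point with all coordinates $1$.

For $S\subseteq\bfJ$, let $\eps_S$ be the map which multiplies the coordinates
in $S$ by $\eps$. Then
\[\eta_S:=\lim_{\eps\to0}\eps_S^*\eta=\sum_\ell A_\ell\,\dlog\ell_S,\]
where $\ell_S=\ell$ if $\ell$ is supported in $S$, and otherwise $\ell_S$ is
obtained from $\ell$ by setting the coordinates in $S$ to zero.

Restrict $\eta$ to the curve $\eps\mapsto\eps_S\one$. Let $R_S$ be its residue
at $\eps=0$, and $Y(\eps)$ the solution with $Y(1)=1$. By Lemma
\ref{ss:normal}, the \emph{regularised holonomy}
\[g_S(\eta)=\lim_{\eps\to0}\eps^{-\sfh R_S}\,Y(\eps)\ \in\ 1+\hbar\A\fml\]
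exists. We write $\eta_i,g_i(\eta)$ when $S=\{i\}$.

An element which commutes with $\eta$ commutes with $g_S(\eta)$. Moreover, if
$A\in\A$ commutes with $\eta$, then
\begin{equation}\label{eq:central}
g_S(\eta+A\,\dlog\ell)=g_S(\eta)\cdot\bigl(\ell_S(\one)/\ell(\one)\bigr)^{\sfh A}.
\end{equation}
The last factor is $1$ when $\ell$ is a coordinate.

\subsection{Compatible faces}\label{ss:square}

Call $S,T\subseteq\bfJ$ \emph{compatible} for $\eta$ in either of two cases:
one of them contains the other; or they are disjoint, and no $\ell$ occurring in
$\eta$ has a support which lies in $S\cup T$ and meets both $S$ and $T$.

\begin{lemma}
If $\eta$ is flat and $S,T$ are compatible, then
\[g_T(\eta_S)\,g_S(\eta)=g_S(\eta_T)\,g_T(\eta).\]
\end{lemma}

\begin{proof}
Pull $\eta$ back by $(\eps,\delta)\mapsto\eps_S\delta_T\one$. A form $\ell$
becomes $a\eps\delta+b\delta+c$ if $S\subseteq T$, and $a\eps+b\delta+c$ if
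$S,T$ are disjoint, with $a,b,c\geq0$. In the second case, $c=0$ forces $ab=0$.
So $\ell$ is always a monomial times a polynomial which is positive on
$[0,1]^2$. Lemma \ref{ss:normal}, applied on a neighbourhood of this square,
gives a solution $G(\eps,\delta)\,\eps^{\sfh R_S}\delta^{\sfh R_T}$ with
$G(0,0)=1$.

Setting $\delta=1$ gives $g_S(\eta)=G(0,1)G(1,1)^{-1}$. Letting $\eps\to0$ in
the equation with respect to $\delta$ shows that $G(0,\delta)\delta^{\sfh R_T}$
is a solution of $\eta_S$ along $\delta\mapsto\delta_T\one$. Hence
$g_T(\eta_S)=G(0,1)^{-1}$. The left--hand side is therefore $G(1,1)^{-1}$, and
by symmetry so is the right--hand side.
\end{proof}

\section{Rank one}\label{se:rank one}

In this section, we embed $U_\hbar\slt$ in $U\slt\fml$, and prove the
intertwining property which dictates our choice of embedding.

\subsection{Conventions}\label{ss:conventions}

Set $a_{ij}=\alpha_j(h_i)$, $d_i=(\alpha_i,\alpha_i)/2$, $q_i=\exp(\hbar d_i)$
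and $[m]_i=(q_i^m-q_i^{-m})/(q_i-q_i^{-1})$. The algebra $\Uhg$ is
topologically generated by $E_i,F_i,H_i$, subject to
\begin{equation}\label{eq:relations}
\begin{gathered}
[H_i,H_j]=0,\qquad [H_i,E_j]=a_{ij}E_j,\qquad [H_i,F_j]=-a_{ij}F_j,\\
[E_i,F_j]=\delta_{ij}[H_i]_i,
\end{gathered}
\end{equation}
and the $q$--Serre relations. Its coproduct $\Delta_\hbar$ is as in \cite{Lu}:
$H_i$ is primitive, $\Delta_\hbar(E_i)=E_i\otimes1+q_i^{H_i}\otimes E_i$ and
$\Delta_\hbar(F_i)=F_i\otimes q_i^{-H_i}+1\otimes F_i$. The symbol $\Delta$
always denotes the cocommutative coproduct of $U\g$. On a vector of
$H_i$--weight $m$, Lusztig's operator $T''_{i,1}$ is
\begin{equation}\label{eq:Lusztig}
S^\hbar_{i,\kappa}=\sum_{a-b+c=-m}(-1)^bq_i^{b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)},
\end{equation}
where $E_i^{(a)}=E_i^a/[a]_i!$ and likewise for $F_i$. We set
$S^\hbar_{i,C}=S^\hbar_{i,\kappa}\,q_i^{H_i^2/4}$.

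Let $\theta$ be the Chevalley involution of $\g$, which sends $e_i,f_i,h_i$ to
$-f_i,-e_i,-h_i$. It fixes every $\K_\alpha$. We shall use freely that an
element of $U\g$ is zero if it acts by zero on all finite--dimensional modules
\cite[2.5.7]{Di}.

\subsection{The rank one generators}\label{ss:generators}

For the rest of this section fix $i$, and omit it from the notation. Put
$\tau=\sfh d_i$, so that $q=\exp(\pi\iota\tau)$ and $\sfh\K=\tau(ef+fe)$. Set
\[\gamma(z)=\frac1{\Gamma(1+\tau z)},\qquad N=\gamma(1)\gamma(-1).\]
The reflection formula for $\Gamma$ reads $z\gamma(z)\gamma(-z)=N[z]$.

Say that a vector $v$ in a finite--dimensional $\slt$--module has \emph{type}
$(p,r)$ if $v=f^pv_0$, where $v_0$ is a highest weight vector of weight $p+r$.
Then
\[hv=(r-p)v,\qquad fe\,v=p(r+1)v,\qquad ef\,v=r(p+1)v.\]
Define $\sfe,\sff$ on such a vector by
\begin{equation}\label{eq:ef}
\sfe\,v=N^{-1}\gamma(p)\gamma(-r-1)\,ev,\qquad
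\sff\,v=N^{-1}\gamma(r)\gamma(-p-1)\,fv.
\end{equation}
Each Taylor coefficient of $\gamma(p)\gamma(-r-1)$ is a symmetric polynomial in
$p$ and $-r-1$, whose sum and product are the eigenvalues of $-h-1$ and $-fe$.
The same applies to $\sff$. Thus $\sfe,\sff$ are elements of $U\slt\fml$. They
reduce to $e,f$ modulo $\hbar$, and $\theta(\sfe)=-\sff$.

\begin{prop}
The elements $q^{1/2}\sfe,\ q^{-1/2}\sff,\ h$ satisfy the relations of
$U_\hbar\slt$. The corresponding operator \eqref{eq:Lusztig} is
$\wt s\exp(\hbar\K/2)$.
\end{prop}

\begin{proof}
In the irreducible module with highest weight vector $v_0$ of weight $n$,
consider the basis
\[v_{p,r}=\prod_{k=1}^p\gamma(k)^{-1}\prod_{k=1}^r\gamma(k)^{-1}\cdot
\frac{f^pv_0}{p!},\qquad p+r=n.\]
The reflection formula gives $\sfe\,v_{p,r}=[r+1]v_{p-1,r+1}$ and
$\sff\,v_{p,r}=[p+1]v_{p+1,r-1}$. These are the formulae for the standard
$U_\hbar\slt$--module. By \cite[Prop.~5.2.2]{Lu}, the operator
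\eqref{eq:Lusztig} attached to $\sfe,\sff$ sends $v_{p,r}$ to
$(-1)^rq^{r(p+1)}v_{r,p}$. The factors $q^{\pm1/2}$ multiply this by
$q^{-(r-p)/2}$, which gives $(-1)^rq^{pr+n/2}v_{r,p}$.

On the other hand, $\exp(\hbar\K/2)$ acts on $v_{p,r}$ by $q^{pr+n/2}$. Also
$\wt s\,v_{p,r}=(-1)^rv_{r,p}$, because this holds for the basis $f^pv_0/p!$
and our normalising factor is symmetric in $p,r$.
\end{proof}

\subsection{A hypergeometric intertwiner}\label{ss:Gauss}

Let $V$ be an irreducible $\slt$--module, $u\in\IC^2$ a highest weight vector,
and $b\in\hbar\IC$. Let $P_0,P_1$ be the projections of $\IC^2\otimes V$ onto
$u\otimes V$ and $fu\otimes V$, and set
\[L=\tau\bigl(e\otimes f+f\otimes e+\tfrac12h\otimes h\bigr)+b.\]
For $v\in V$, let $y(x)$, $x>0$, be the solution of
\begin{equation}\label{eq:ODE}
\frac{dy}{dx}=-\Bigl(\frac{P_0}{x}+\frac{P_1}{x+1}\Bigr)Ly,\qquad
\lim_{x\to0}x^{P_0L}y=u\otimes\Gamma(1-b-\tau h/2)^{-1}v.
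\end{equation}
Define $M:V\fml\to(\IC^2\otimes V)\fml$ by $Mv=\lim_{x\to\infty}x^Ly$.

\begin{lemma}
$M\sfe=\Delta(\sfe)M$.
\end{lemma}

\begin{proof}
Let $v$ have type $(p,r)$, and write $w=u\otimes v=w_++w_-$, where $w_+$ has
type $(p,r+1)$ and $w_-$ has type $(p-1,r)$. Then $Lw_\pm=\xi_\pm w_\pm$ and
$P_0Lw=\xi_0w$, where
\[\xi_+=b+\tfrac\tau2(p+r),\qquad\xi_-=b-\tfrac\tau2(p+r+2),\qquad
\xi_0=b+\tfrac\tau2(r-p).\]
Put $A_\pm=\xi_\pm-\xi_0$, so that $A_+=\tau p$ and $A_-=-\tau(r+1)$. We claim
that
\begin{equation}\label{eq:M}
Mv=c_+\gamma(-r-1)\,w_++c_-\gamma(p)\,w_-,\qquad
c_\pm=\frac{\Gamma(1+\xi_\mp-\xi_\pm)}{\Gamma(1-\xi_\pm)}.
\end{equation}

If $p=0$, then $w_-=0$ and $y=x^{-\xi_0}w/\Gamma(1-\xi_0)$, so the claim holds.
If $p>0$, then $y$ takes values in the two--dimensional weight space spanned by
$w_\pm$. Write $P_0y=y_0w$ and $\vartheta=x\,d/dx$. Eliminating $P_1y$ from
\eqref{eq:ODE} gives
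\[\Bigl((\vartheta+\xi_+)(\vartheta+\xi_-)+\frac d{dx}(\vartheta+\xi_0)\Bigr)y_0=0.\]
Since $x^{\xi_0}y_0$ is holomorphic at $0$, it follows that
\[y_0=\frac{x^{-\xi_0}}{\Gamma(1-\xi_0)}\,{}_2F_1(A_+,A_-;1-\xi_0;-x).\]
The connection formula between $0$ and $\infty$ \cite[\S14.51]{WW} now gives
\[y_0=\sum_\pm\frac{\Gamma(A_\mp-A_\pm)}{\Gamma(A_\mp)\,\Gamma(1-\xi_\pm)}\,
x^{-\xi_\pm}\bigl(1+O(x^{-1})\bigr).\]
Here the formula is applied for small $\hbar\neq0$, and then expanded at
$\hbar=0$, where all its terms are holomorphic. Next, $P_0w=w$ and
$P_0Lw=\xi_0w$ imply
\[P_0w_\pm=\frac{A_\mp}{A_\mp-A_\pm}\,w.\]
Since $y=(1+O(x^{-1}))x^{-L}Mv$, comparing the coefficients of $x^{-\xi_\pm}$
and using $\Gamma(1+z)=z\Gamma(z)$ shows that the coefficient of $w_\pm$ in $Mv$
is $c_\pm/\Gamma(1+A_\mp)$. This is \eqref{eq:M}.

The constants $c_\pm$ depend only on $V$ and $b$. The vector $ev$ has type
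$(p-1,r+1)$, and the two components of $u\otimes ev$ are $\Delta(e)w_\pm$. By
\eqref{eq:ef} and \eqref{eq:M}, both $M\sfe\,v$ and $\Delta(\sfe)Mv$ are
therefore equal to
\[N^{-1}\gamma(p)\gamma(-r-1)\Bigl(c_+\gamma(-r-2)\,\Delta(e)w_+
+c_-\gamma(p-1)\,\Delta(e)w_-\Bigr).\qedhere\]
\end{proof}

\section{The walls of the Weyl chamber}\label{se:walls}

In this section, we transport $\sfe_i,\sff_i$ from the wall $\alpha_i=0$ to the
base point, and compute the monodromy in the same terms. The simple roots
identify the fundamental chamber with $\IR_{>0}^\bfI$, and $\omega$ is a flat
logarithmic form on it. We abbreviate $g_i(\omega)$ to $g_i$.

\subsection{Transport from a wall}\label{ss:transport}

Let $\eta$ be a logarithmic form in a set of coordinates which includes
$\alpha_i$, with values in an algebra $\A$ receiving a homomorphism from $U\g$.
For $a\in U\slt^i\fml$, set
\[a^\eta=g_i(\eta)^{-1}\,a\;g_i(\eta).\]
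Say that $\eta$ \emph{splits at $i$} if
$\eta_i=\frac12\K_i\,\dlog\alpha_i+\eta'$, where $\eta'$ commutes with
$\slt^i$. In that case, \eqref{eq:central} gives $g_S(\eta_i)=g_S(\eta')$ for
every $S$, so that
\begin{equation}\label{eq:commutes}
g_S(\eta_i)\ \text{ commutes with }\ \slt^i.
\end{equation}

\begin{lemma}
If $\eta$ is flat and splits at $i$, and $S$ is compatible with $\{i\}$, then
\[g_S(\eta)\,a^\eta=a^{\eta_S}\,g_S(\eta)\qquad\text{for all }a\in U\slt^i\fml.\]
\end{lemma}

\begin{proof}
By Lemma \ref{ss:square}, $g_i(\eta)g_S(\eta)^{-1}=g_S(\eta_i)^{-1}g_i(\eta_S)$.
Now use \eqref{eq:commutes}.
\end{proof}

\subsection{The elements $\sfE_i,\sfF_i$}\label{ss:EF}

Define
\[\sfE_i=\sfe_i^{\,\omega}=g_i^{-1}\sfe_i\,g_i,\qquad
\sfF_i=\sff_i^{\,\omega}=g_i^{-1}\sff_i\,g_i.\]
Since $g_i$ has weight zero and is fixed by $\theta$, these elements of
$U\g\fml$ have weights $\pm\alpha_i$, and $\theta(\sfE_i)=-\sfF_i$.

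\begin{lemma}
The form $\omega$ splits at every $i\in\bfI$. If $a_{ij}=0$, then
$[\sfE_i,\sfF_j]=0$.
\end{lemma}

\begin{proof}
The set $\sfPhi_+\setminus\{\alpha_i\}$ is a union of $\alpha_i$--strings. The
roots in one string $X$ have the same restriction to the wall $\alpha_i=0$.
The spaces $\bigoplus_{\alpha\in X}\g_{\pm\alpha}$ are dual $\slt^i$--modules,
so $\sum_{\alpha\in X}\K_\alpha$ commutes with $\slt^i$. This proves the first
claim.

If $a_{ij}=0$, then $\{i\}$ and $\{j\}$ are compatible. By Lemma
\ref{ss:transport}, $g_j\sfE_ig_j^{-1}=g_i(\omega_j)^{-1}\sfe_i\,g_i(\omega_j)$.
This commutes with $\slt^j$ by \eqref{eq:commutes}, and in particular with
$\sff_j=g_j\sfF_jg_j^{-1}$.
\end{proof}

\subsection{Monodromy}\label{ss:local}

Let $Y$ be the solution of $\omega$ with $Y(\one)=1$, and set
$\Theta=\prod_{\alpha\in\sfPhi_+}\alpha^{\sfh(\alpha,\alpha)h_\alpha^2/8}$. Then
$Y$ and $\Theta Y$ are fundamental solutions of $\nabla_\kappa$ and $\nabla_C$.

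\begin{lemma}
In these fundamental solutions, the $i$th generator of $B_W$ acts on $V\fml$ by
\[\mu_i=g_i^{-1}\,\wt s_i\exp(\hbar\K_i/2)\,g_i\qquad\text{and}\qquad
\mu_i\,q_i^{h_i^2/4}\]
respectively.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ss:normal} at the point where $\alpha_i=0$ and $\alpha_k=1$
for $k\neq i$. Near it, $Y=G\,\alpha_i^{\sfh\K_i/2}g_i$. This point is fixed by
$s_i$, and $\omega$ is invariant under the joint action of $s_i$ and
$\Ad(\wt s_i)$. So $\Ad(\wt s_i)(G\circ s_i)=G$ by uniqueness, and
\[\wt s_i\,(Y\circ s_i)=G\,\alpha_i^{\sfh\K_i/2}\,\wt s_i\exp(\hbar\K_i/2)\,g_i
=Y\mu_i.\]
Since $s_i$ permutes $\sfPhi_+\setminus\{\alpha_i\}$, we also have
$\Ad(\wt s_i)(\Theta\circ s_i)=\Theta\,q_i^{h_i^2/4}$. The last factor commutes
with $Y$ and $\mu_i$, which gives the second formula.
\end{proof}

\section{The shift operator}\label{se:shift}

In this section, we construct an analogue for the elements $\sfE_i,\sfF_i$ of
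tensoring with a highest weight vector.

\subsection{}\label{ss:shift}

Fix $j\in\bfI$. Let $\lambda$ be the $j$th fundamental weight, $U$ the
irreducible module of highest weight $\lambda$, and $u\in U$ a highest weight
vector. Let $V$ be a finite--dimensional $\g$--module. The algebra $U\g\fml$
acts on $(U\otimes V)\fml$ through $\Delta$.

\begin{thm}
There is a $\IC\fml$--linear map $\Sigma:V\fml\to(U\otimes V)\fml$ such that
\begin{enumerate}
\item $\Sigma v=u\otimes v$ modulo $\hbar$;
\item $\Sigma$ commutes with $\sfE_i$ and $\sfF_i$ for all $i\neq j$;
\item $\Sigma$ commutes with $\sfE_j$.
\end{enumerate}
\end{thm}

The proof occupies \ref{ss:Fuchsian}--\ref{ss:wall j}.

\subsection{A Fuchsian system}\label{ss:Fuchsian}

Adjoin to the simple roots a coordinate $x$, with index $0$. For a weight $\nu$
of $U$, let $P_\nu$ be the projection of $U\otimes V$ onto $U_\nu\otimes V$, and
set $\ell_\nu=x+\lambda-\nu$. This linear form has non--negative coefficients,
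and it involves $\alpha_j$ unless $\nu=\lambda$. Let
$\Omega=\Omega_\h+\sum_{\alpha\in\sfPhi}x_\alpha\otimes x_{-\alpha}$ be the
invariant tensor of $\g$, with $\Omega_\h\in\h\otimes\h$. Consider the
$\End(U\otimes V)$--valued logarithmic form
\[\wo=\Delta(\omega)-\rho\,\Omega,\qquad\text{where}\quad
\rho=\sum_\nu P_\nu\,\dlog\ell_\nu.\]

\begin{lemma}
The form $\wo$ is flat, and splits at every $i\in\bfI$.
\end{lemma}

\begin{proof}
It is closed. Since $\Delta(\omega)$ is flat and commutes with $\Omega$,
\[\wo\wedge\wo=\bigl(\rho\,\Omega\wedge\rho-\Delta(\omega)\wedge\rho
-\rho\wedge\Delta(\omega)\bigr)\,\Omega.\]
We have
\begin{equation}\label{eq:Delta omega}
\Delta(\omega)=\omega\otimes1+1\otimes\omega
+\sum_{\alpha\in\sfPhi}x_\alpha\otimes x_{-\alpha}\,\dlog\alpha.
\end{equation}
The terms $\Omega_\h$, $\omega\otimes1$ and $1\otimes\omega$ commute with every
$P_\nu$, and do not contribute to the bracket. Put $\ell=\ell_\nu$ and
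$\ell'=\ell_{\nu+\alpha}$. The coefficient of $(x_\alpha\otimes x_{-\alpha})P_\nu$
in the bracket is
\[\dlog\ell'\wedge\dlog\ell-\dlog\alpha\wedge\dlog\ell-\dlog\ell'\wedge\dlog\alpha
=\dlog\frac{\ell'}\alpha\wedge\dlog\frac\ell\alpha.\]
This vanishes because $\ell/\alpha=\ell'/\alpha+1$.

The forms $\ell_\nu$, for $\nu$ in one $\alpha_i$--string of weights, agree on
$\alpha_i=0$. The sum of the corresponding $P_\nu$ commutes with $\slt^i$, as
does $\Omega$. Together with Lemma \ref{ss:EF}, this shows that $\wo$ splits at
$i$.
\end{proof}

\subsection{Definition of $\Sigma$}\label{ss:definition}

We compare the specialisations $\wo_\bfI$ and $\wo_0$. The first is
$\wo_\bfI=\Delta(\omega)-\Omega\,\dlog x$, so $g_i(\wo_\bfI)=\Delta(g_i)$ for
all $i\in\bfI$. Lemma \ref{ss:transport} then gives
\begin{equation}\label{eq:infinity}
g_\bfI(\wo)\,a^{\wo}=\Delta(a^\omega)\,g_\bfI(\wo),\qquad
a\in U\slt^i\fml,\quad i\in\bfI.
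\end{equation}

For the second, let $\lambda^\sharp\in\h$ correspond to $\lambda$ under
$(\cdot,\cdot)$. Then $\K_\alpha u=(\lambda,\alpha)u$ for $\alpha\in\sfPhi_+$,
and
\[\Omega(u\otimes v)=u\otimes\lambda^\sharp v
+\sum_{\alpha\in\sfPhi_+}x_{-\alpha}u\otimes x_\alpha v.\]
In $\wo_0$, the forms $\ell_\lambda$ and $\ell_{\lambda-\alpha}$ are replaced by
$x$ and $\alpha$. The terms $x_{-\alpha}u\otimes x_\alpha v$ therefore cancel
against those coming from \eqref{eq:Delta omega}, and
\[\wo_0(u\otimes v)=u\otimes\Bigl(\omega
+\frac12\sum_{\alpha\in\sfPhi_+}(\lambda,\alpha)\,\dlog\alpha
-\lambda^\sharp\,\dlog x\Bigr)v.\]
Define $\jmath:V\fml\to(U\otimes V)\fml$ by
\[\jmath(v)=u\otimes\Gamma(1-\sfh\lambda^\sharp)^{-1}v.\]
Since $\lambda^\sharp$ commutes with $\omega$, \eqref{eq:central} shows that,
for any $S\subseteq\{0\}\cup\bfI$,
\begin{equation}\label{eq:zero}
g_S(\wo_0)\,\jmath\doteq\jmath\;g_{S\setminus\{0\}}(\omega),
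\end{equation}
where $\doteq$ denotes equality up to an invertible scalar.

The shift operator is
\[\Sigma=g_\bfI(\wo)\,\Sigma_0,\qquad\text{where}\quad
\Sigma_0=g_0(\wo)^{-1}\jmath.\]
It clearly satisfies (1). By \eqref{eq:infinity}, to prove (2) and (3) it
suffices to show that
\begin{equation}\label{eq:goal}
a^{\wo}\,\Sigma_0=\Sigma_0\,a^\omega
\end{equation}
for $a\in U\slt^i\fml$ with $i\neq j$, and for $a=\sfe_j$.

\subsection{The walls $i\neq j$}

The sets $\{0\}$ and $\{i\}$ are compatible for $\wo$, since $\ell_\lambda=x$
and every other $\ell_\nu$ involves $\alpha_j$. By Lemma \ref{ss:transport},
$a^{\wo}\Sigma_0=g_0(\wo)^{-1}a^{\wo_0}\jmath$. The algebra $\slt^i$ kills $u$
and commutes with $\lambda^\sharp$, so $\jmath$ commutes with $a$. Hence
$a^{\wo_0}\jmath=\jmath\,a^\omega$ by \eqref{eq:zero}, and \eqref{eq:goal}
holds.

\subsection{The wall $j$}\label{ss:wall j}

Let $S=\{0,j\}$ and $\eta=\wo_S$, and set
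\[Z=g_j(\eta)\,g_S(\wo),\qquad M=g_j(\eta)\,g_0(\eta)^{-1}\jmath.\]
Both $\{j\}$ and $\{0\}$ are compatible with $S$. By Lemma \ref{ss:transport},
$\sfe_j^{\,\wo}=Z^{-1}\Delta(\sfe_j)Z$. By Lemma \ref{ss:square} and
\eqref{eq:zero},
\[\Sigma_0=g_S(\wo)^{-1}g_0(\eta)^{-1}g_S(\wo_0)\,\jmath\doteq Z^{-1}M\,g_j.\]
Thus \eqref{eq:goal} for $a=\sfe_j$ amounts to $\Delta(\sfe_j)M=M\sfe_j$. We
show that $M$ is a direct sum of the maps of Lemma \ref{ss:Gauss}.

The holonomies $g_0(\eta)$ and $g_j(\eta)$ are computed in the plane where
$\alpha_k=1$ for all $k\neq j$. Since $\lambda(h_j)=1$, the only linear forms
in $\wo$ which are supported in $S$ are $\alpha_j$, $x$ and $x+\alpha_j$. The
restriction of $\eta$ to this plane is therefore
\begin{equation}\label{eq:plane}
\tfrac12\Delta(\K_j)\,\dlog\alpha_j-P_\lambda\Omega\,\dlog x
-P_{\lambda-\alpha_j}\Omega\,\dlog(x+\alpha_j).
\end{equation}
Identify $\IC u\oplus\IC f_ju=U_\lambda\oplus U_{\lambda-\alpha_j}$ with $\IC^2$.
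The element $\beta=\lambda^\sharp-d_jh_j/2$ commutes with $\slt^j$, so $V$ is a
sum of irreducible $\slt^j$--modules $V'$ on each of which $\sfh\beta$ is a
scalar $b$. The form \eqref{eq:plane} preserves $\IC^2\otimes V'$. On this
subspace, in the notation of \ref{ss:Gauss},
\[\sfh P_\lambda\Omega=P_0L,\qquad\sfh P_{\lambda-\alpha_j}\Omega=P_1L,\]
while $\sfh\lambda^\sharp=b+\tau h_j/2$ on $V'$. The operator
\[R=\tfrac\sfh2\Delta(\K_j)-L
=\tfrac\sfh2(\K_j\otimes1+1\otimes\K_j)-\tfrac\tau2h_j\otimes h_j-b\]
commutes with $L$ by the first expression, and with $P_0,P_1$ by the second.
Consequently, if $v\in V'$ and $y$ is the solution of \eqref{eq:ODE}, then
$\alpha_j^R\,y(x/\alpha_j)$ is a solution of \eqref{eq:plane}. This gives
\begin{align*}
g_0(\eta)\,y(1)&=\lim_{x\to0}x^{P_0L}y(x)=\jmath(v),\\
g_j(\eta)\,y(1)&=\lim_{\eps\to0}\eps^{-\sfh\Delta(\K_j)/2}\eps^R\,y(1/\eps)
=\lim_{x\to\infty}x^Ly(x).
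\end{align*}
So the restriction of $M$ to $V'$ is the map of Lemma \ref{ss:Gauss}, and it
commutes with $\sfe_j$. This completes the proof of Theorem \ref{ss:shift}.
\qed

\section{The monodromy theorem}\label{se:monodromy}

In this section, we derive the relations of $\Uhg$ from Theorem \ref{ss:shift},
and prove Theorem \ref{ss:main}.

\subsection{Symbols}\label{ss:symbol}

For $0\neq y\in U\g$, let $\bar y\in S\g$ be its principal symbol for the PBW
filtration.

\begin{lemma}
Let $u$ be a vector in a $\g$--module $U$, and $\g_u\subseteq\g$ its
annihilator. If $\Delta(y)(u\otimes v)=u\otimes yv$ for all $v$ in all
finite--dimensional modules, then $\bar y\in S\g_u$.
\end{lemma}

\begin{proof}
The hypothesis implies that $(\Delta(y)-1\otimes y)(u\otimes1)=0$ in
$U\otimes U\g$. Let $y$ have degree $n\geq1$, and let $\{y_a\}$ be a basis of
$\g$ containing a basis of $\g_u$. The second tensor factor of this expression
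has degree at most $n-1$, and its image in $U\otimes S^{n-1}\g$ is
$\sum_ay_au\otimes\partial\bar y/\partial y_a$. The vectors $y_au$ with
$y_a\notin\g_u$ are linearly independent. Hence $\bar y$ does not involve those
$y_a$.
\end{proof}

\subsection{The mixed relations}\label{ss:mixed}

\begin{prop}
For $i\neq j$ there is $c_{ji}\in1+\hbar\IC\fml$ such that
\[\sfE_j\sfF_i=c_{ji}\,\sfF_i\sfE_j.\]
Moreover $c_{ij}c_{ji}=1$, and $c_{ij}=1$ if $a_{ij}=0$.
\end{prop}

\begin{proof}
Choose a linear functional $\chi$ on $U\g$ with $\chi(e_jf_i)=1$. Put
$c_{ji}=\chi(\sfE_j\sfF_i)/\chi(\sfF_i\sfE_j)$ and
$X=\sfE_j\sfF_i-c_{ji}\sfF_i\sfE_j$, so that $\chi(X)=0$. Suppose that $X\neq0$,
and let $y\in U\g$ be its first non--zero coefficient in $\hbar$. Then $y$ has
weight $\alpha_j-\alpha_i$, and $\chi(y)=0$.

Let $k\neq i$, and let $u_k$ be a highest weight vector of the $k$th
fundamental representation. By Theorem \ref{ss:shift}, the corresponding shift
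operators commute with $\sfE_j$ and $\sfF_i$, hence with $X$. Taking leading
terms gives $\Delta(y)(u_k\otimes v)=u_k\otimes yv$. The common annihilator of
the $u_k$, $k\neq i$, is $\n_+\oplus\IC h_i\oplus\IC f_i$, where $\n_\pm$ are
the sums of the positive and negative root spaces. By Lemma \ref{ss:symbol},
\[\bar y\in S(\n_+\oplus\IC h_i\oplus\IC f_i).\]
The same argument applies to $\theta(X)=\sfF_j\sfE_i-c_{ji}\sfE_i\sfF_j$, with
$i$ and $j$ exchanged. It gives
\[\bar y\in S(\n_-\oplus\IC h_j\oplus\IC e_j).\]
So $\bar y$ is a polynomial in $e_j$ and $f_i$. By its weight, it is a non--zero
multiple of $e_jf_i$. As $\alpha_j-\alpha_i$ is not a weight of $\IC\oplus\g$,
the element $y$ is itself a non--zero multiple of $e_jf_i$. This contradicts
$\chi(y)=0$.

Thus $X=0$. The relation $\theta(X)=0$ gives $c_{ij}c_{ji}=1$, and the last
claim is Lemma \ref{ss:EF}.
\end{proof}

\subsection{The isomorphism}\label{ss:iso}

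Since the Dynkin diagram has no cycles, we can choose $t_i\in\hbar\IC\fml$ such
that
\begin{equation}\label{eq:t}
\log c_{ji}=a_{ji}t_j-a_{ij}t_i\qquad\text{for all }i\neq j.
\end{equation}
Indeed, by Proposition \ref{ss:mixed} this is one equation for each edge. It is
solved by fixing $t_i=0$ at one vertex of each component, and proceeding along
the edges. Put $z_i=\exp(t_ih_i^2/4)$.

\begin{thm}
The assignment
\[H_i\mapsto h_i,\qquad E_i\mapsto q_i^{1/2}\,z_i\sfE_iz_i^{-1},\qquad
F_i\mapsto q_i^{-1/2}\,z_i\sfF_iz_i^{-1}\]
extends to an isomorphism $\varphi:\Uhg\to U\g\fml$ which is the identity
modulo $\hbar$. For every finite--dimensional $\g$--module $V$, the operator
$S^\hbar_{i,\kappa}$ acts on $\varphi^*(V\fml)$ by $\mu_i$.
\end{thm}

\begin{proof}
Denote the proposed images by $E_i,F_i$ as well. The relations
\eqref{eq:relations} which involve the $H_i$ on the left hold for weight
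reasons, and $[E_i,F_i]=[h_i]_i$ by Proposition \ref{ss:generators}. We have
\[z_j\sfE_jz_j^{-1}=\sfE_j\exp\bigl(t_j(h_j+1)\bigr),\qquad
z_i\sfF_iz_i^{-1}=\sfF_i\exp\bigl(t_i(1-h_i)\bigr).\]
For $i\neq j$, it follows that
$E_jF_i=c_{ji}\exp(a_{ij}t_i-a_{ji}t_j)F_iE_j$, which is $F_iE_j$ by
\eqref{eq:t}. So all of \eqref{eq:relations} hold.

The $q$--Serre relations follow by a standard argument. For $i\neq j$, consider
the adjoint action of the $i$th copy of $U_\hbar\slt$ on $\End(V)\fml$:
\[\ad(E_i)w=E_iw-q_i^{h_i}wq_i^{-h_i}E_i,\qquad
\ad(F_i)w=[F_i,w]\,q_i^{h_i}.\]
If $w$ has weight $m$ and $\ad(F_i)w=0$, then
\[\ad(F_i)\ad(E_i)^kw=[k]_i\,[1-m-k]_i\,\ad(E_i)^{k-1}w.\]
This applies to $w=E_j$, with $m=a_{ij}$. It shows that the $q$--Serre element
$w'=\ad(E_i)^{1-a_{ij}}E_j$ is killed by $\ad(F_i)$. Since $w'$ has positive
weight, the same formula shows that $w'\neq0$ would imply $\ad(E_i)^kw'\neq0$
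for all $k$. That is impossible, because $\End(V)$ has finitely many weights.
So $w'$ acts by zero on every $V$, and is zero. Applying $\theta$, which
exchanges $E_i$ and $F_i$ up to scalars, gives the relations among the $F_i$.

Thus $\varphi$ is a homomorphism, and it is the identity modulo $\hbar$. It is
bijective because both algebras are $\hbar$--adically complete and separated,
and the target is torsion--free. Finally, $z_i$ commutes with $g_i$, $\wt s_i$
and $\K_i$. By Proposition \ref{ss:generators}, $S^\hbar_{i,\kappa}$ therefore
acts by $\Ad(z_ig_i^{-1})\bigl(\wt s_i\exp(\hbar\K_i/2)\bigr)=\mu_i$.
\end{proof}

\subsection{Proof of Theorem \ref{ss:main}}

Through $\varphi^{-1}$, the module $\V$ is a formal deformation of the
$\g$--module $V$. It is trivial, since $H^1(\g,\End V)=0$. Hence
$\V\cong\varphi^*(V\fml)$. By Theorem \ref{ss:iso}, the operators
$S^\hbar_{i,\kappa}$ and $S^\hbar_{i,C}$ act on this module by $\mu_i$ and
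$\mu_iq_i^{h_i^2/4}$. By Lemma \ref{ss:local}, these are the monodromy
operators of $\nabla_\kappa$ and $\nabla_C$. \qed

\section{The quasi--Coxeter quasitriangular structure}\label{se:qc}

In this section, we deduce the structural results of \cite[\S8, \S10]{TL3} from
Theorem \ref{ss:iso}. They concern one simple factor at a time, so we assume
that the Dynkin diagram $D$ of $\g$ is connected.

\subsection{De Concini--Procesi associators}\label{ss:DCP}

We recall some material from \cite{DCP} and \cite[Part I]{TL2}. For a
subdiagram $B\subseteq D$, let $\g_B\subseteq\g$ and $\Uhg_B\subseteq\Uhg$ be
the corresponding subalgebras, $\Omega_B$ the invariant tensor of $\g_B$, and
$\K_B$ the sum of the $\K_\alpha$ over its positive roots.

A nested set on a connected diagram $B$ is a family of connected subdiagrams
which includes $B$, and in which any two members are either comparable, or
disjoint and not joined by an edge. Let $\F$ be a maximal nested set and
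$B\in\F$. The members of $\F$ contained in $B$ form a maximal nested set $\F_B$
on $B$. Its maximal proper members are the components of $B\setminus i$, for a
unique vertex $i=i(B,\F)$.

For each connected $B$, fix a combination $x_B$ of the $\alpha_i$, $i\in B$,
with positive coefficients. A maximal nested set $\F$ on $D$ determines
coordinates $\{u_B\}_{B\in\F}$ by $x_B=\prod_{B\subseteq B'\in\F}u_{B'}$. In
these coordinates, $\omega-\frac12\sum_{B\in\F}\K_B\,\dlog u_B$ is holomorphic
at $u=0$. Let $\Psi_\F$ be the solution on the fundamental chamber given by
Lemma \ref{ss:normal}, and set $\Phi_{\G\F}=\Psi_\G^{-1}\Psi_\F$. These
associators have weight zero and counit $1$. Their support and forgetfulness
properties imply the following.
\begin{itemize}
\item[$(*)$] If $B\in\F\cap\G$ and $\F\setminus\F_B=\G\setminus\G_B$, then
$\Phi_{\G\F}$ lies in $U\g_B\fml$, and depends only on $\G_B$ and $\F_B$.
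\end{itemize}
In particular, $\Phi_{\G\F}$ makes sense for maximal nested sets on any
connected $B$. The $\Phi_{\G\F}$ and the elements
$S^\nabla_{i,C}=\wt s_i\exp(\hbar C_i/2)$ form the quasi--Coxeter structure on
$U\g\fml$ attached to the Casimir connection.

\subsection{The quasi--Coxeter isomorphism}\label{ss:qc iso}

Set $\varphi_\F=\Ad(\Psi_\F(\one))^{-1}\circ\varphi$. The following says that
$\{\varphi_\F\}$ is an isomorphism of quasi--Coxeter algebras.

\begin{prop}\hfill
\begin{enumerate}
\item $\varphi_\G=\Ad(\Phi_{\G\F})\circ\varphi_\F$.
\item If $\{i\}\in\F$, then $\varphi_\F$ maps $S^\hbar_{i,\kappa}$ to
$\wt s_i\exp(\hbar\K_i/2)$, and $S^\hbar_{i,C}$ to $S^\nabla_{i,C}$.
\item If $B\in\F$, then $\varphi_\F$ restricts to an isomorphism
$\Uhg_B\to U\g_B\fml$, which depends only on $\F_B$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) holds by definition. Suppose that $\{i\}\in\F$. Write $x_{\{i\}}=k_i\alpha_i$
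and $\omega_i=\frac12\K_i\,\dlog\alpha_i+\omega'$. As $\alpha_i\to0$, the
function $x_{\{i\}}^{-\sfh\K_i/2}\Psi_\F$ tends to the solution of $\omega'$ on
the wall which has the normal form of Lemma \ref{ss:normal} at $u=0$. This
solution commutes with $\slt^i$, because $\omega'$ does. Hence
$g_i\Psi_\F(\one)$ is the product of $k_i^{\sfh\K_i/2}$ and an element commuting
with $\slt^i$. It follows that
\[\varphi_\F(E_i)=\Ad\bigl(z_ik_i^{-\sfh\K_i/2}\bigr)(q_i^{1/2}\sfe_i),\qquad
\varphi_\F(F_i)=\Ad\bigl(z_ik_i^{-\sfh\K_i/2}\bigr)(q_i^{-1/2}\sff_i).\]
These lie in $U\slt^i\fml$, and do not depend on $\F$. Part (2) now follows from
Proposition \ref{ss:generators}.

For (3), given $i\in B$, choose $\G\ni\{i\},B$ with
$\G\setminus\G_B=\F\setminus\F_B$. By (1) and $(*)$, the images of $E_i,F_i$
under $\varphi_\F$ lie in $U\g_B\fml$ and depend only on $\F_B$. The restriction
is bijective since it is the identity modulo $\hbar$.
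\end{proof}

We write $\varphi_\F:\Uhg_B\to U\g_B\fml$ for the isomorphism thus attached to a
maximal nested set $\F$ on $B$.

\subsection{Drinfeld's theorem}\label{ss:Drinfeld}

Let $\Phi_B$ be the KZ associator of $\g_B$, so that
$(U\g_B\fml,\Delta,\Phi_B,\exp(\hbar\Omega_B))$ is a quasitriangular
quasibialgebra. If $B$ is disconnected or empty, $\Phi_B$ is the product of the
associators of its components. A twist is an element
$J\in1+\hbar U\g_B^{\otimes2}\fml$ which is sent to $1$ by the counit in either
factor. Twisting by $J$ replaces $\Delta,\Phi,R$ with
\begin{gather*}
\Delta_J=J\Delta(\cdot)J^{-1},\qquad R_J=J^{21}RJ^{-1},\\
\Phi_J=(1\otimes J)\,(\id\otimes\Delta)(J)\;\Phi\;
(\Delta\otimes\id)(J)^{-1}(J\otimes1)^{-1}.
\end{gather*}
Let $\psi:\Uhg_B\to U\g_B\fml$ be an isomorphism which is the identity modulo
$\hbar$. Say that $J$ is \emph{adapted} to $\psi$ if $(\Phi_B)_J=1$, and $\psi$
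carries the coproduct and the universal $R$--matrix $R_B$ of $\Uhg_B$ to
$\Delta_J$ and $\exp(\hbar\Omega_B)_J$.

Drinfeld's theorem \cite{Dr1,Dr2}, \cite[Ch.~XIX]{Ka} states that some $\psi$
has an adapted twist. Then every $\psi$ has one. Indeed, by Whitehead's lemma
any other is of the form $\Ad(a)\circ\psi$, where $a\in1+\hbar U\g_B\fml$ has
counit $1$, and $a^{\otimes2}J\Delta(a)^{-1}$ is adapted to it.

We shall also use two standard identities in the quantum group. First,
\begin{equation}\label{eq:r}
R_B=1+\hbar(\Omega_B-r_B)\mod\hbar^2,
\end{equation}
where $r_B$ is the sum of $x_\alpha\otimes x_{-\alpha}-x_{-\alpha}\otimes x_\alpha$
over the positive roots of $\g_B$. Second, by \cite[Prop.~5.3.4]{Lu},
\begin{equation}\label{eq:coproduct}
\Delta_\hbar(S^\hbar_{i,C})=R_{\{i\}}^{21}\cdot S^\hbar_{i,C}\otimes S^\hbar_{i,C}.
\end{equation}

\subsection{Relative twists}\label{ss:structure}

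Given twists $F_{(B;i)}$ labelled by connected diagrams $B$ and vertices
$i\in B$, and a maximal nested set $\F$ on a connected diagram, set
$F_\F=\prod_{B\in\F}F_{(B;i(B,\F))}$, with smaller diagrams written to the left.

\begin{thm}
There are twists $F_{(B;i)}\in U\g_B^{\otimes2}\fml$ of weight zero with the
following properties. Here $\F,\G$ are any maximal nested sets on a connected
subdiagram of $D$.
\begin{enumerate}
\item $F_{(B;i)}$ commutes with $\Delta(\g_{B\setminus i})$, and
$(\Phi_B)_{F_{(B;i)}}=\Phi_{B\setminus i}$.
\item $F_\G\,\Delta(\Phi_{\G\F})=\Phi_{\G\F}^{\otimes2}\,F_\F$.
\item For $J=F_{(\{i\};i)}$, one has
$\Delta_J(S^\nabla_{i,C})=\exp(\hbar\Omega_{\{i\}})_J^{21}\cdot
S^\nabla_{i,C}\otimes S^\nabla_{i,C}$.
\item $F_{(B;i)}-F_{(B;i)}^{21}=\hbar(r_B-r_{B\setminus i})$ modulo $\hbar^2$.
\item $F_\F$ is adapted to $\varphi_\F$.
\end{enumerate}
\end{thm}

In the language of \cite{TL2,TL3}, properties (1)--(3) say that the Casimir and
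KZ data, together with the $F_{(B;i)}$, make $U\g\fml$ a quasi--Coxeter
quasitriangular quasibialgebra. Property (4) is the normalisation imposed there.
Property (5) and Proposition \ref{ss:qc iso} say that $\{\varphi_\F\}$ is an
isomorphism of such structures from $\Uhg$.

\begin{proof}
For each connected $B$, choose one maximal nested set $\F_0$ on $B$, and a twist
$J_{\F_0}$ adapted to $\varphi_{\F_0}$. For any maximal nested set $\F$ on $B$,
the twist
\[J_\F=\Phi_{\F\F_0}^{\otimes2}\,J_{\F_0}\,\Delta(\Phi_{\F\F_0})^{-1}\]
is adapted to $\varphi_\F$. The $J_\F$ satisfy the identity in (2). They have
weight zero, since the $H_k$ are primitive and $\varphi_\F(H_k)=h_k$.

Let $i=i(B,\F)$, and let $B_1,\ldots,B_m$ be the components of $B\setminus i$.
Put $\bar J_\F=\prod_kJ_{\F_{B_k}}$, and define
\[F_{(B;i)}=\bar J_\F^{-1}J_\F.\]
Each $\Uhg_{B_k}$ is a Hopf subalgebra of $\Uhg_B$. So, by Proposition
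\ref{ss:qc iso}(3), the coproducts $\Delta_{J_\F}$ and $\Delta_{\bar J_\F}$
agree on $U\g_{B\setminus i}\fml$. Hence $F_{(B;i)}$ commutes with
$\Delta(\g_{B\setminus i})$. Moreover
$(\Phi_B)_{J_\F}=1=(\Phi_{B\setminus i})_{\bar J_\F}$, and twisting both sides
by $\bar J_\F^{-1}$ gives the second half of (1).

The element $F_{(B;i)}$ depends only on $B$ and $i$. Indeed, if $i(B,\G)=i$,
then by $(*)$ the associator $\Phi_{\G\F}=\prod_k\Phi_{\G_{B_k}\F_{B_k}}$ lies
in $U\g_{B\setminus i}\fml$, and
\[\bar J_\G^{-1}J_\G
=\Delta(\Phi_{\G\F})\,\bar J_\F^{-1}J_\F\,\Delta(\Phi_{\G\F})^{-1}
=\bar J_\F^{-1}J_\F.\]
By induction on $B$, it follows that $F_\F=J_\F$. This proves (2) and (5).
Property (3) is the image of \eqref{eq:coproduct} under $\varphi_{\{\{i\}\}}$.
Finally, \eqref{eq:r} and (5) give $J_\F-J_\F^{21}=\hbar r_B$ modulo $\hbar^2$,
which implies (4).
\end{proof}

\end{document}
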